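\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Quot{Quot}
\DeclareMathOperator\Sym{Sym}

\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}} \def\bF{{\mathbf{F}}}
\def\bA{{\mathbf{A}}} \def\bP{{\mathbf{P}}} \def\bG{{\mathbf{G}}}
\def\bH{{\mathbf{H}}} \def\bR{{\mathbf{R}}}

\def\cO{{\mathcal{O}}} \def\cX{{\mathcal{X}}} \def\cY{{\mathcal{Y}}}
\def\cW{{\mathcal{W}}} \def\cK{{\mathcal{K}}} \def\cG{{\mathcal{G}}}
\def\cL{{\mathcal{L}}} \def\cV{{\mathcal{V}}} \def\cJ{{\mathcal{J}}}

\def\rH{{\rm H}}
\def\crys{{\rm crys}}
\def\NS{{\rm NS}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
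\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The Tate conjecture for supersingular elliptic surfaces]
 {The Tate conjecture for \\ supersingular elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the Picard rank of a surface in characteristic $p$ equals its second Betti number, then its second crystalline cohomology is purely of slope $1$. The Tate conjecture predicts the converse. We prove this converse for all elliptic surfaces, with no restriction on the characteristic, the base curve or the geometric genus. It follows that the Birch and Swinnerton-Dyer conjecture holds for every elliptic curve over a global function field whose $L$-function is supersingular. The proof uses torus localization on a Quot scheme attached to the continuous family of Tate--Shafarevich twists of the surface.
\end{abstract}

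\maketitle

\section*{Introduction}

Let $X$ be a smooth projective surface over an algebraically closed field $k$ of characteristic $p>0$, with Picard rank $\rho(X)$ and second Betti number $b_2(X)$. The divisor classes span a subspace of dimension $\rho(X)$ and slope $1$ in the isocrystal $\rH^2_\crys(X/W)\otimes\bQ$. We call $X$ \emph{supersingular} if the whole isocrystal has slope $1$. Thus
\[
	\rho(X)=b_2(X) \quad\Longrightarrow\quad X \text{ is supersingular.}
\]
A surface over $\bF_q$ is supersingular precisely when every eigenvalue of Frobenius on $\rH^2$ is $q$ times a root of unity, so the Tate conjecture predicts the opposite implication. For K3 surfaces this was conjectured by Artin \cite{Artin74}. We prove it for \emph{elliptic} surfaces, that is, for surfaces fibered over a curve with smooth generic fiber of genus one.

\begin{theorem}\label{thm:main}
Let $X$ be a supersingular elliptic surface over $k$. Then $\rho(X)=b_2(X)$.
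\end{theorem}

For elliptic K3 surfaces this is a theorem of Artin \cite{Artin74}, which rests on his work with Swinnerton-Dyer \cite{ASD73}. The Tate conjecture is also known for elliptic surfaces dominated by a product of curves, such as the isotrivial ones and those defined by four monomials, see \cite{Ulmer11}. Hamacher, Yang and Zhao \cite{HYZ} and Guo and Yang \cite{GuoYang} have proved it for elliptic surfaces of height one over a curve of genus one, for $p\geq 11$. Their method requires geometric genus one. In Theorem~\ref{thm:main} the geometric genus is arbitrary.

Over finite fields we obtain the following two consequences.

\begin{theorem}\label{thm:bsd}
Let $E$ be a non-constant elliptic curve over a global function field with field of constants $\bF_q$. Assume that every reciprocal root of the polynomial $L(E,T)$ is $q$ times a root of unity. Then the rank of $E$ equals its analytic rank, the Tate--Shafarevich group of $E$ is finite, and the Birch and Swinnerton-Dyer formula holds.
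\end{theorem}

\begin{theorem}\label{thm:tate}
The Tate conjecture holds for every supersingular surface over a finite field that is not of general type.
\end{theorem}

The proof of Theorem \ref{thm:main} uses supersingularity only once. It implies that the Tate--Shafarevich twists of the Jacobian of $X$ move in a family of the largest possible dimension. Only finitely many members of this family have a section, so that having a section is a condition of the expected codimension. We then suppose that there is a transcendental class, and integrate monomials in classes derived from it over a Quot scheme attached to the family. The integrals vanish for degree reasons. On the other hand they can be computed by torus localization, and for one of them the contribution of the sections is non-zero while all other contributions add up to zero.

The family of twists goes back to Artin \cite{Artin74}. For K3 surfaces it has been studied by Bragg and Lieblich \cite{BraggLieblich}, and Zou \cite{Zou} has used it to construct rational curves. Localization on Quot schemes of surfaces as a source of relations is due to Marian, Oprea and Pandharipande \cite{MOP17}. The idea that such relations can annihilate the transcendental part of a surface is that of the proof of Bloch's conjecture for complex surfaces with $p_g=0$ in \cite{OpenAI}. There are two new ingredients here. The twists absorb the obstruction space $\rH^2(X,\cO_X)$ (Lemma~\ref{lemma:local}), and a polynomiality property (Proposition~\ref{prop:polynomial}) controls the largest fixed loci without any obstruction theory. The latter is needed because the family of twists is not complete, and its limits may be singular.

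\begin{remark}
The argument does not cover supersingular surfaces of general type. Their Brauer groups are just as large, but they give families of gerbes instead of families of surfaces, and we have no substitute for Proposition~\ref{prop:polynomial} in that setting.
\end{remark}

\section{The family of Tate--Shafarevich twists}\label{sec:twists}

Until \S\ref{subsec:proofs} we fix a relatively minimal supersingular elliptic surface $\pi\colon J\to B$ with a section, and we assume that its generic fiber $E$ over $K=k(B)$ is not constant. Let $g$ be the genus of $B$, and put
\[
	\chi := \chi(\cO_J), \qquad u := \chi-1+g.
\]
We have $b_1(J)=2g$, every section has self-intersection $-\chi$, and there are only finitely many sections of bounded degree.

Choose a non-empty open $B^\circ\subsetneq B$ over which $\pi$ is smooth, and a point $\infty\in B\smallsetminus B^\circ$. For a scheme over $B$, a superscript $\circ$ denotes its part over $B^\circ$.

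\subsection{Recap on flat cohomology}

\begin{proposition}\label{prop:flat}
Let $e$ be a sufficiently large power of $p$. The \'etale sheaf on perfect $k$-schemes associated with $S\mapsto \rH^2(S\times J,\mu_e)$ is represented by a perfect algebraic group $G$, whose identity component $G^0$ is unipotent of dimension $u$.
\end{proposition}

\begin{proof}
For representability and unipotence see \cite{Milne76,Berthelot81}. There is an exact sequence
\[
	0\to \rH^2(J,\bZ_p(1))/e \to \rH^2(J,\mu_e) \to \rH^3(J,\bZ_p(1))[e]\to 0
\]
with finite first term. By Illusie--Raynaud \cite{IllusieRaynaud83} and Crew's formula, the torsion of $\rH^3(J,\bZ_p(1))$ has finite exponent and dimension
\[
	\chi-1+\tfrac12 b_1(J) - \sum_{\lambda<1}(1-\lambda)m_\lambda,
\]
where $m_\lambda$ is the multiplicity of the slope $\lambda$ in $\rH^2_\crys$. See \cite[Ch.~1]{Yang} for an account. Since $J$ is supersingular, the sum is zero.
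\end{proof}

\subsection{Construction of the family}

Fix such an $e$, and put $U:=\bA^u$.

\begin{proposition}\label{prop:family}
There exist a projective morphism $\pi\colon\cX\to U\times B$ and a finite morphism $\varphi\colon\cX^\circ\to U\times J^\circ$ over $U\times B^\circ$ such that
\begin{enumerate}
\item \'etale locally on $U\times B$, the scheme $\cX$ is isomorphic to $U\times J$;
\item $\cX^\circ$ is a torsor under $J^\circ$, and $\varphi(x+y)=\varphi(x)+ey$ for $y\in J^\circ$;
\item the set $U_0$ of $t\in U(k)$ for which the fiber $X_t\to B$ has a section is finite and non-empty;
\item there are ample line bundles $H$ on $J$ and $A$ on $\cX$ with $A=\varphi^*H$ on $\cX^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
The scheme $G^0$ is the perfection of $\bA^u$. The obstruction to lifting the tautological element of $G(G^0)$ to $\rH^2(G^0\times J,\mu_e)$ lies in the second cohomology of the affine scheme $G^0$ with coefficients in a finite $p$-group, and so it vanishes. Descending to finite level, we obtain a class $\beta\in\rH^2(U\times J,\mu_e)$ that identifies the perfection of $U$ with $G^0$. We subtract the pull-back of its restriction to the zero section. This does not change the map to $G$, because $\rH^2(B,\mu_e)$ is finite and $G^0$ is connected. So we may assume that $\beta$ is trivial along the zero section.

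The Brauer class of $\beta$ vanishes \'etale locally on $U\times B$, by a theorem of Artin (\cite[\S 3]{Grothendieck68}, \cite[Thm.~1.8]{COP02}). It therefore defines a class in the first cohomology of the relative Picard sheaf. By the N\'eron mapping property, the projection $\Pic_{E/K}\to E$ extends to a map from this sheaf to the N\'eron model $\cJ$ of $E$. We obtain a $\cJ$-torsor on $U\times B$ killed by $e$. Twisting $U\times J$ by it gives a smooth algebraic space $\cX$, and a trivialization of $e$ times the torsor gives $\varphi$. These satisfy (1) and (2).

The surface $X_t$ has a section if and only if the image of $\beta_t$ in $\Br J$ vanishes, that is, if and only if $t$ maps to the finite subgroup $\NS(J)/e$ of $G(k)$. This proves (3).

Choose $H$ ample and extend $\varphi^*H$ to $\cX$. For $x\in B\smallsetminus B^\circ$ there is a $\bQ$-divisor supported over $U\times\{x\}$ whose addition makes the degrees on all fiber components equal, and hence positive. (By Zariski's lemma it exists \'etale locally and is unique up to a multiple of the fiber, so it descends.) Clearing denominators and adding a multiple of the fiber over $\infty$ we obtain (4), and with it the projectivity of $\pi$.
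\end{proof}

\subsection{Limits of twists}

\begin{proposition}\label{prop:limits}
There exist a normal projective variety $V$ of dimension $u$, a dense open $V'\subset V$ with a proper surjection $V'\to U$, and a flat $V$-scheme $\cY$ with a finite morphism $\varphi\colon\cY\to V\times J$, such that
\begin{enumerate}
\item over $V'\times B^\circ$ the map $\varphi$ is the base change of $\cX^\circ\to U\times J^\circ$;
\item for all $t\in V(k)$ the surface $Y_t$ is integral, and its generic fiber $\Gamma$ over $B$ is regular and geometrically irreducible, with $\chi(\cO_\Gamma)=0$;
\item if $\Gamma$ has a $K$-point, then $t\in V'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the normalization of $J$ in the function field of the geometric generic fiber of $\cX\to U$. By Alexeev and Knutson \cite[Thm.~0.4]{AlexeevKnutson10}, geometrically reduced schemes finite over $J$ with given numerical invariants form a proper stack with finite diagonal. Such a stack has a finite cover by a scheme \cite[Thm.~2.7]{EHKV01}. So the normalization spreads out to a flat family $\cY$ with geometrically reduced fibers over a normal projective alteration $V$ of a compactification of $U$. Let $V'$ be the preimage of $U$. By Serre's criterion $\cY$ is normal, which gives (1).

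Let $t\in V(k)$. Put $R=k[[s]]$ and choose $\Spec R\to V$ with closed point $t$ and generic point in $V'$. Let $\cO$ be the local ring of $B_R$ at the generic point of the special fiber. Then $\cY_\cO$ is flat over $\cO$ and finite over $E_\cO$. Its generic fiber is a torsor under $E$, and its special fiber is $\Gamma$. Let $\cO'\supset\cO$ be a discrete valuation ring over whose fraction field the torsor has a point $x$. The map $y\mapsto\varphi(x)+ey$ extends to a finite map $E_{\cO'}\to E_{\cO'}$, so the normalization of $\cY_{\cO'}$ is $E_{\cO'}$. Hence $\Gamma$ is geometrically irreducible. As $Y_t$ is reduced, purely two-dimensional and finite over $J$, it is integral.

By flatness $\chi(\cO_\Gamma)=0$. If $\Gamma$ were not regular, then its normalization would have positive Euler characteristic. It would be a conic over its field of constants, and could not dominate $E$. This proves (2).

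A $K$-point of the regular curve $\Gamma$ is a smooth point. If there is one, then the torsor becomes trivial over the henselization of $\cO$, and so does the Brauer class of $\beta$. By patching, this Brauer class on $J_{\Frac R}$ extends over the generic point of the special fiber of $J_R$. By Gabber's purity theorem (see \cite{Cesnavicius19}) it extends to an $e$-torsion class on $J_R$. Line bundles extend as well, so $\beta$ extends to $\rH^2(J_R,\mu_e)$. Since $G^0$ is closed in $G$, the map $\Spec\Frac R\to U$ extends to $\Spec R$. Since $V'\to U$ is proper, we have $t\in V'$.
\end{proof}

By (2) the scheme $\cY$ is flat over $V\times B$. We also write $A$ for the line bundle $\varphi^*H$ on $\cY$. Passing to a power, we assume that $A$ is very ample on all $X_t$ and $Y_t$, and that
\begin{equation}\label{eq:vanishing}
	\rH^1(F,A^j)=0 \qquad (j\geq 1)
\end{equation}
for every geometric fiber $F$ of $\cX\to U\times B$ and of $\cY\to V\times B$.

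\section{Intersection theory with a transcendental class}\label{sec:transcendental}

In the rest of the paper cohomology has coefficients in $\bQ_\ell$ with $\ell\neq p$, and Tate twists are omitted. A class in $\rH^{2j}$ is said to have degree $j$. We denote by $w$ the generator, of degree $1$, of the $\bG_m$-equivariant cohomology of a point.

\subsection{The classes $\mu$ and $\nu$}

Assume, with a view to a contradiction, that $\rho(J)<b_2(J)$. Then there is a class $\tau\in\rH^2(J)$ orthogonal to all curves and with $\tau^2\neq0$. It vanishes on the fibers of $\pi$, so we can fix a lift to $\rH^2_c(J^\circ)$, again denoted $\tau$. Let $f\in\rH^2_c(J^\circ)$ be the class of a fiber.

For a perfect complex $\cG$ on $S\times J^\circ$ and a class $\alpha\in\rH^2_c(J^\circ)$, integration over $J^\circ$ of $\ch_j(\cG)\cup\alpha$ gives a class $\ch_j(\cG)/\alpha$ of degree $j-1$ on $S$. Given a positive integer $d$, to be fixed in \S\ref{sec:quot}, we put
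\[
	\mu(\cG) := \ch_2(\cG)/\tau, \qquad
	\nu(\cG) := \ch_3(\cG)/\tau + \tfrac1d\,\big(\ch_2(\cG)/f\big)\,\mu(\cG).
\]
The same definitions apply to virtual and to equivariant complexes.

\begin{definition}
Let $S\to\Theta$ be a morphism of projective schemes. A class in $\rH^*(S)[w]$ is \emph{small} over $\Theta$ if it vanishes on every closed fiber.
\end{definition}

\begin{lemma}\label{lemma:small}
A product of more than $2\dim\Theta$ small classes is zero. If for every closed fiber $S_\theta$ there is a closed curve $\Gamma\subset J^\circ$ such that the restriction of $\cG$ is supported on $S_\theta\times\Gamma$, then $\ch(\cG)/\tau$ is small. If the curves $\Gamma$ are vertical, then so is $\ch(\cG)/f$.
\end{lemma}

\begin{proof}
The small classes form the first step of the Leray filtration. This filtration is multiplicative, and zero beyond step $2\dim\Theta$. For the other assertions, note that $\tau$ has degree zero on each component of $\Gamma$, and hence comes from $\rH^2_c(J^\circ\smallsetminus\Gamma)$. The same holds for $f$ if $\Gamma$ is vertical.
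\end{proof}

\subsection{Families of finite subschemes}

Put $\kappa:=-1/(e^2\tau^2)$. Given integers $a,b\geq0$ we define non-zero constants
\begin{equation}\label{eq:c}
	c(i) := \kappa^i\,\frac{\lfloor a/2+2i\rfloor!\;\lfloor b/2-i\rfloor!}{(a+4i)!\;(b-2i)!}
	\qquad (0\leq i\leq b/2).
\end{equation}

\begin{proposition}\label{prop:polynomial}
Let $\Phi\to\Theta\to V$ be morphisms of projective varieties with $\Phi$ smooth, and let $Z\subset\cY\times_V\Phi$ be finite flat of degree $r$ over $\Phi$. Let $\mu,\nu\in\rH^*(\Phi)[w]$ be classes of degrees $1$ and $2$ that differ from $\mu(\varphi_*\cO_Z)$ and $\nu(\varphi_*\cO_Z)$ by classes that are small over $\Theta$. Then
\[
	i\,\mapsto\, c(i)\,\mu^{a+4i}\nu^{b-2i} \qquad (0\leq i\leq b/2)
\]
is a polynomial function of degree at most $2r-(a+2b)+10\dim\Theta$.
\end{proposition}

\begin{proof}
Put $\theta=\dim\Theta$ and $\Delta=a+2b$. We may replace $\Phi$ by a smooth alteration \cite{deJong96}. So we may assume that there is a flag $\emptyset=Z_0\subset Z_1\subset\cdots\subset Z_r=Z$ with $Z_i$ flat of degree $i$. The kernel of $\cO_{Z_i}\to\cO_{Z_{i-1}}$ is a line bundle $\cL_i$ on $\Phi$, placed along a section $\sigma_i$. It is trivial away from the locus where $\sigma_i$ meets an earlier section. Put
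\[
	\lambda_i=c_1(\cL_i),\quad \tau_i=(\varphi\sigma_i)^*\tau,\quad
	m=\tfrac1d\sum_i(\varphi\sigma_i)^*f,\quad z_j=\sum_i\lambda_i^j\tau_i^2.
\]
Since $\tau\cdot c_1(J)=0$, the Riemann--Roch theorem gives
\begin{equation}\label{eq:mu-nu}
	\mu=\sum_i\tau_i+\mu',\qquad \nu=\sum_i(\lambda_i+m)\tau_i+\nu',
\end{equation}
with $\mu'$ and $\nu'$ small.

\emph{Step 1: a decomposition of $z_2$.} Let $\cY^{[1,2]}\to V$ be the Hilbert scheme of flags of lengths $1$ and $2$. Let $j<i$. On the open set where $\sigma_i$ meets no earlier section other than $\sigma_j$, the pair $(\sigma_j,\sigma_i)$ has a natural lift to $\cY^{[1,2]}$, given near $\{\sigma_j=\sigma_i\}$ by the degree two part of $Z_i$ along these sections. After another alteration this lift extends to $\Phi$. (If the open set is empty, take any lift.) Let $\cL_{ji}$ be the second line bundle of the resulting flag, and $\lambda_{ji}$ its Chern class. We have
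\[
	z_2=\tfrac12\kappa z_0^2+\varepsilon+\varepsilon',
\]
where
\[
	\varepsilon=\sum_i\Big(\lambda_i^2-\sum_{j<i}\lambda_{ji}^2\Big)\tau_i^2,\qquad
	\varepsilon'=\sum_{j<i}\big(\lambda_{ji}^2-\kappa\tau_j^2\big)\tau_i^2.
\]

On the open set where $\sigma_i$ meets at most one earlier section we have $\cL_i\cong\bigotimes_{j<i}\cL_{ji}$, and the classes $\lambda_{ji}$ have disjoint supports. So $\lambda_i^2-\sum\lambda_{ji}^2$ is represented by a cycle on the locus where $\sigma_i$ meets two earlier sections.

We claim that $\varepsilon'$ is small. Each of its terms is pulled back from $\cY^{[1,2]}$, so let us restrict to $Y_t^{[1,2]}$. Represent $\tau^2$ by a multiple of a general point of $J$. Then the term has compact support in the open set where the second point is a smooth point of $Y_t$. This open set is the blow-up of $Y_t\times Y_t^{\rm sm}$ along the diagonal. It is an integral fourfold, so it suffices to show that the term has degree zero. On the blow-up of $Y_t$ in a smooth point, $\lambda_{ji}^2$ has degree $-1$ and $\tau_j^2$ has degree $e^2\tau^2$. The claim follows from the choice of $\kappa$.

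\emph{Step 2: a generating function.} If $x^3=0$ then $\exp(x)=(1+x)\exp(x^2/2)$. Since $\tau_i^3=0$, we obtain from (\ref{eq:mu-nu}) the identity of power series
\begin{equation}\label{eq:wick}
	\exp(\xi\mu+\eta\nu)=\exp\big(\tfrac12\xi^2z_0+\tfrac14\kappa\eta^2z_0^2\big)\cdot\Psi(\xi,\eta),
\end{equation}
where $\Psi=\sum\Psi_{\alpha\beta}\,\xi^\alpha\eta^\beta$ is the product of $\prod_i\big(1+(\xi+\eta\lambda_i+\eta m)\tau_i\big)$ and
\[
	\exp\Big(\xi\mu'+\eta\nu'+\xi\eta\,(z_1+z_0m)
	+\tfrac12\eta^2(\varepsilon+\varepsilon'+2z_1m+z_0m^2)\Big).
\]

\emph{Step 3: counting sections.} We claim that if $\Psi_{\alpha\beta}\,z_0^j$ is non-zero of degree $\Delta$, then
\begin{equation}\label{eq:order}
	\alpha+\beta\leq 2(2r-\Delta)+20\theta.
\end{equation}
Expand this class, and choose a non-zero monomial. It is a product of
\begin{enumerate}
\item a factor $\prod_{i\in I}\tau_i\prod_{i\in I'}\lambda_i$ with $I'\subset I\subset\{1,\ldots,r\}$;
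\item some factors $z_0$, and a number $h$ of factors equal to $m$, $z_1$ or $\varepsilon$;
\item at most $2\theta$ small factors $\mu'$, $\nu'$ or $\varepsilon'$.
\end{enumerate}
The formula for $\Psi$ shows that $\alpha+\beta\leq|I|+2h+4\theta$.

Choose a fiber of $J$ for each factor $m$, and a point of $J$ for each factor $z_0$, $z_1$ or $\varepsilon$, all pairwise disjoint. The factors $m,z_0,z_1,\varepsilon$ have degrees $1,2,3,4$. They are represented by cycles on the loci where respectively at least $1,1,2,3$ of the $\varphi\sigma_i$ lie in the chosen fiber or point. The factor $\lambda_i$ is represented by a cycle on the locus where $\sigma_i$ meets an earlier section. By the refined intersection product, the product of all these factors is represented by a cycle on the intersection of these loci. This cycle has a component $\Phi'$ on which $\prod_{i\in I}\tau_i$ is non-zero.

Group the indices into clusters, according to equality of the $\sigma_i$ on $\Phi'$. Consider a cluster with $n_1>0$ elements in $I$, of which $n_2$ are in $I'$. It does not map to any of the chosen fibers or points, since $\tau$ vanishes on these. We have $n_1\leq2$ since $\tau^3=0$. The least element of the cluster is not in $I'$, so twice its size is at least
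\[
	n_1+(n_2+1)\,\geq\,(n_1+n_2)+n_1/2.
\]
Adding up over these clusters and over the chosen fibers and points, we see that $2r$ exceeds the total degree of the factors (1) and (2) by at least $|I|/2+h$. That total degree is at least $\Delta-8\theta$. This proves (\ref{eq:order}).

\emph{Step 4: conclusion.} Taking the coefficient of $\xi^{a+4i}\eta^{b-2i}$ in (\ref{eq:wick}) gives
\[
	c(i)\,\mu^{a+4i}\nu^{b-2i}=\sum_{\alpha,\beta}c_{\alpha\beta}
	\binom{\lfloor a/2\rfloor+2i}{\lfloor\alpha/2\rfloor}
	\binom{\lfloor b/2\rfloor-i}{\lfloor\beta/2\rfloor}\,
	\Psi_{\alpha\beta}\,z_0^{(\Delta-\alpha-2\beta)/2}.
\]
Here the sum runs over $\alpha\equiv a$ and $\beta\equiv b$ modulo $2$ with $\alpha+2\beta\leq\Delta$, and the constants $c_{\alpha\beta}$ do not depend on $i$. The proposition now follows from (\ref{eq:order}).
\end{proof}

\section{A Quot scheme over the family of twists}\label{sec:quot}

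\subsection{The linear system}

Consider the sections $P\subset X_t$ for all $t\in U_0$. We call $P$ \emph{minimal} if $A\cdot P$ is smallest among all of these. There are finitely many minimal sections. Fix $N\geq11$ such that for every minimal $P$ the bundle $A^N(-P)$ is very ample over $B$ and has vanishing $R^1\pi_*$. Put
\[
	L:=A^N\otimes\pi^*\cO_B(l\infty),
\]
and let $d\geq 11$ be the degree of $L$ on the fibers of $\pi$. The integer $l$ will be taken sufficiently large. We write $O(1)$ for quantities bounded in terms of the data fixed so far, independently of $l$.

The linear systems $|L|$ on the $X_t$ form a projective bundle $\bP\to U$. Let $P$ be minimal. Then $L(-P)$ is very ample without higher cohomology. A general $D\in|L-P|$ is smooth and irreducible, and meets $P$ transversally in a divisor $\Sigma$. The numbers
\[
	\delta:=D\cdot P=l+O(1),\qquad n:=\dim|L-P|=(d-1)l+O(1)
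\]
and the genus $g_D=n+O(1)$ do not depend on $P$. Since $\delta=L\cdot P+\chi$ we have
\begin{equation}\label{eq:dimension}
	\dim\bP=u+n+(L\cdot P+1-g)=n+\delta.
\end{equation}
This equality is the point of Proposition \ref{prop:flat}.

\begin{lemma}\label{lemma:non-minimal}
If $P$ is a section that is not minimal, then $\dim|L-P|<n$.
\end{lemma}

\begin{proof}
Put $h=N(A\cdot P)$, and let $h_0<h$ be its value for minimal sections. Choose two sections of $A^N$ without common zero on $P$. By the base point free pencil trick, their products with $\rH^0(B,\cO(l\infty))$ span a subspace of $\rH^0(P,L)$ of dimension at least $\min(l+h+1-g,\,2l+2-3g)$. This exceeds $l+h_0+1-g$, which is the number of conditions imposed on $|L|$ by a minimal section.
\end{proof}

\subsection{The Quot scheme near the minimal sections}

The \emph{horizontal degree} of a one-dimensional sheaf is the dimension of the space of sections of its generic fiber over $B$. Let $Q\to\bP$ be the relative Quot scheme parametrizing curves $C\in\bP$ together with a subsheaf $\cK\subset\cO_C^2$ of horizontal degree $d$ such that
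\begin{equation}\label{eq:hilbert}
	\chi(\cK\otimes A^j)=\chi(\cO_C\otimes A^j)-(n+\delta)\quad\text{for all }j.
\end{equation}
The torus $T=\bG_m$ acts on $\cO_C^2$ with weights $1$ and $-1$, and hence on $Q$. The fixed points are the sums of ideals $\cK=I_1\oplus I_2$. We write $Q_j$ for the open and closed part of $Q^T$ where $I_2$ has horizontal degree $j$. Exchanging the two summands gives an involution $\iota$ of $Q$ that maps $Q_j$ to $Q_{d-j}$.

At a point of $Q_1$ the curve $C$ contains a section. So every irreducible subvariety of $Q_1$ maps into $P+|L-P|$ for some $t\in U_0$ and some section $P\subset X_t$. If $P$ is minimal and $D$ is general, then the points of $Q_1$ over $C=P+D$ are given by
\begin{equation}\label{eq:fixed}
	I_1=\cO_D(-\Sigma-Z),\qquad I_2=\cO_P(-\Sigma-Z'),
\end{equation}
with $Z\subset D$ and $Z'\subset P$ effective of total degree $n$. Let $\Phi_P$ be the closure of the locus where $Z'=\emptyset$. It is an irreducible component of $Q^T$ of dimension $2n$, birational to $\Sym^nX_t$. Put
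\[
	r_1:=\delta+n+1-g_D,\qquad r_2:=\delta+1-g,\qquad v:=2n+r_1+r_2.
\]

\begin{lemma}\label{lemma:local}
Near a general point of $\Phi_P$ the scheme $Q$ has pure dimension $v$, and $Q^T\subset Q$ is a regular embedding. The normal bundle has weights $-2$ and $2$, with multiplicities $r_1$ and $r_2$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:ext}
	\Ext^1_C(I_1,\cO_C/I_2)=0,\qquad \Ext^1_C(I_2,\cO_C/I_1)=0.
\end{equation}
We have $\cO_C/I_2=\cO_D$ and $\cO_C/I_1=\cO_P\oplus\cO_Z$. A branch of a node has no local self-extensions in degree one, so the two groups are $\rH^1(D,\cO(\Sigma+Z))$ and $\rH^1(P,\cO(\Sigma))$. The second vanishes since $\delta$ is large. By duality and adjunction we have
\[
	h^1(D,\cO(\Sigma))\leq h^0(X_t,\omega\otimes L(-2P))+O(1)=(d-2)l+O(1)\leq n,
\]
so the first vanishes for general $Z$.

Embed $\cX$ in a projective space over $U$ in such a way that $\rH^1(C,\cO(1))=0$. The Hilbert scheme $\bH$ of curves in this projective space is then smooth at $C$, and smooth over the deformation space of $C$. Let $\bR\to\bH$ be the relative Quot scheme of $\cO^2$ on the universal curve, so that locally $Q=\bR\times_\bH\bP$.

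We claim that $\bR$ is smooth at $(C,\cK)$. Deformations of a nodal curve together with a torsion-free sheaf of rank one are unobstructed \cite[\S 3]{CKV15}. The obstruction to deforming the map $\cK\to\cO_C^2$ along with them lies in $\Ext^1(\cK,\cO_C^2)$, and it can be changed by any element in the image of $\Ext^1(\cK,\cK)$. So it suffices to check that the four maps $\Ext^1(I_i,I_j)\to\Ext^1(I_i,\cO_C)$ are surjective. For $i\neq j$ this follows from (\ref{eq:ext}). For $i=j$ they are the surjections $\rH^1(\cO_D)\to\rH^1(\cO_D(Z))$ and $\rH^1(\cO_P)\to\rH^1(\cO_P)$. This proves the claim.

The moving part of the tangent space of $\bR$ is that of $\Hom(\cK,\cO_C^2/\cK)$, namely
\[
	\rH^0(D,\cO(\Sigma+Z))\oplus\rH^0(P,\cO(\Sigma)).
\]
The summands have weights $-2$ and $2$, and dimensions $r_1$ and $r_2$.

The fixed locus $\bR^T$ contains all deformations of $C$ that preserve the $\delta$ nodes, with any choice of $Z$. Hence $\dim\bR^T\geq\dim\bH-\delta+n$, and (\ref{eq:dimension}) gives
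\[
	\dim(\bR^T\times\bP)\geq\dim\bH+2n.
\]
Now $Q$ is cut out in the smooth scheme $\bR\times\bP$ by $\dim\bH$ invariant functions. Their zero locus on the smooth scheme $\bR^T\times\bP$ is $Q^T$, which has dimension $2n$. So they form a regular sequence there. It follows that $Q$ is a local complete intersection, and that $Q^T\subset Q$ is a regular embedding with the same normal bundle as $\bR^T\subset\bR$.
\end{proof}

\subsection{Compactification and localization}\label{subsec:localization}

The schemes $\cY^\circ$ and $\cX\times_UV'$ glue to a scheme that is projective over an open subset of $V\times B$, with relatively ample bundle $A$. Extend it to a projective scheme $\cW$ over $V\times B$.

The direct images of $A^N$ from $\cX\times_UV'$ and from $\cY$ agree over $V'\times B^\circ$. So there is a divisor $M$ supported on $B\smallsetminus B^\circ$, independent of $l$, such that over $V'$ every section of $L$ defines a section of the line bundle $\bar L:=A^N\otimes\cO_B(l\infty+M)$ on $\cY$. Let $\bar\bP\to V$ be the relative linear system of $\bar L$. It is projective, and since the $Y_t$ are integral it carries a flat family of Cartier divisors $C$. We define $\bar Q$ as the reduced closure of $Q':=Q\times_UV'$ in
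\[
	\bar\bP\times_V\Quot(\cO_\cW^2/V).
\]
It is projective, carries actions of $T$ and $\iota$, and its part over $V'$ is $Q'_{\rm red}$.

Over $B^\circ$ the universal quotient of $\cO_\cW^2$ factors through $\cO_C^2$, because it is flat and does so over a dense open subset of $\bar Q$. So the family $\cK\subset\cO_C^2$, restricted to $B^\circ$, extends flatly to $\bar Q$. As before we have a decomposition $\bar Q^T=\coprod_{j=0}^d\bar Q_j$. Let $\cG$ be the equivariant class $\varphi_*\cO_C-\varphi_*\cK$ on $\bar Q\times J^\circ$, and put
\[
	\mu:=\mu(\cG),\qquad\nu:=\nu(\cG).
\]
The same formulas define classes on $Q$, with the same pull-back to $Q'$. Set
\[
	b:=r_1+r_2-2=2l+O(1),\qquad a:=2n-b,
\]
and define
\[
	\gamma_i:=\mu^{a+4i}\nu^{b-2i}\qquad(0\leq i\leq b/2).
\]
The class $\gamma_i$ has degree $v-2$, and is a product of $2n+2i$ factors.

Let $\zeta$ be the part of the fundamental cycle of $Q$ formed by the components that contain some $\Phi_P$ or $\iota\Phi_P$. It is a $T$-invariant cycle of dimension $v$. Since $V'\to U$ is proper and surjective, $\zeta$ is the push-forward of a $T$-invariant rational cycle on $Q'$. Let $\bar\zeta$ be the closure of that cycle in $\bar Q$. By the localization theorem \cite[Thm.~1]{EdidinGraham98}, the rational equivariant Chow groups of $\bar Q^T$ and $\bar Q$ agree after inverting $w$. So we can write
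\begin{equation}\label{eq:localization}
	\bar\zeta=\sum_\Phi c_\Phi\,w^{\dim\Phi-v}\,[\Phi],
\end{equation}
a finite sum over subvarieties $\Phi\subset\bar Q^T$, with $c_\Phi\in\bQ$. Averaging, we may assume that both sides are invariant under $\iota$ combined with $w\mapsto-w$. Put
\[
	S_j(i):=\sum_{\Phi\subset\bar Q_j}c_\Phi\,w^{\dim\Phi-v}\int_\Phi\gamma_i\;\in\;\bQ_\ell\,w^{-2}.
\]
The integral of $\gamma_i$ over $\bar\zeta$ is a polynomial in $w$ of degree $-2$, hence zero. We conclude that
\begin{equation}\label{eq:relation}
	\sum_{j=0}^dS_j(i)=0,\qquad S_j(i)=S_{d-j}(i).
\end{equation}

\section{Contributions of the fixed loci}\label{sec:contributions}

We now evaluate the terms of (\ref{eq:relation}), and deduce the theorems of the introduction.

\subsection{Curves without a large component}

\begin{proposition}\label{prop:middle}
If $2\leq j\leq d-2$ then $S_j(i)=0$ for all $i$.
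\end{proposition}

\begin{proof}
By Lemma \ref{lemma:small} the classes $\mu$ and $\nu$ on $\bar Q_j$ are small over the image of $\bar Q_j$ in $\bar\bP$. It therefore suffices to show that this image has dimension less than $n$. Every component of a curve $C$ in the image has horizontal degree at most $d-2$. We will show that on each $Y_t$ such curves depend on at most $(d-2)l+O(1)$ parameters.

Let $Y'\to Y_t$ be a resolution, and $Y'\to B'\to B$ the Stein factorization. By Proposition \ref{prop:limits} the map $B'\to B$ is purely inseparable, say of degree $s$, and the general fiber $F'$ of $Y'\to B'$ is integral of arithmetic genus one. In particular $\dim\Pic Y'\leq g+1$. Put $d_0=d/N$, so that $A\cdot F'=d_0/s$ and $A\cdot C=d_0l+O(1)$.

Let $D\subset Y'$ be an integral curve of horizontal degree $h>0$. Subtracting a general fiber from $D$ lowers $h^0$ by at most $D\cdot F'=h/s$. After more than $s(A\cdot D)/d_0$ such steps the degree with respect to $A$ is negative, and no sections are left. So $D$ moves in a family of dimension at most $h(A\cdot D)/d_0+h+g+1$. A vertical integral curve that moves is a fiber $F'$, and it moves in dimension $1=s(A\cdot F')/d_0$.

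The curve $C$ has at most $d$ horizontal components. Their horizontal degrees are at most $d-2$ and divisible by $s$, so also $s\leq d-2$. Summing over the components, we find at most $(d-2)(A\cdot C)/d_0+O(1)$ parameters, as required.
\end{proof}

\subsection{Curves containing a section}

\begin{proposition}\label{prop:sections}
We have $S_1(i)=0$ for $i>0$, and $S_1(0)\neq0$.
\end{proposition}

\begin{proof}
By part (3) of Proposition \ref{prop:limits} we have $\bar Q_1\subset Q'$. Restricting (\ref{eq:localization}) to $Q'$ and pushing forward gives an expression of the same kind for $\zeta$ on $Q$. By the projection formula we may use this expression to compute $S_1(i)$.

Let $\Phi\subset Q_1$ be a subvariety with $\int_\Phi\gamma_i\neq0$. It maps to $|L-P|$ for some section $P\subset X_t$, and $\mu$ and $\nu$ are small over its image. By Lemmas \ref{lemma:small} and \ref{lemma:non-minimal} we have $i=0$, the section $P$ is minimal, and $\Phi$ dominates $|L-P|$. So the generic point of $\Phi$ is of the form (\ref{eq:fixed}). It follows that on all of $\Phi$ we have inclusions $I_1\subset\cO_D(-P)$ and $I_2\subset\cO_P(-D)$, with finite flat cokernels of total length $n$. After an alteration these cokernels are filtered by line bundles along sections $\sigma_1,\ldots,\sigma_n$ with values in $X_t$.

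Let $\tau_t\in\rH^2(X_t)$ be the image of $\varphi^*\tau\in\rH^2_c(X_t^\circ)$. It is orthogonal to all curves, and $\tau_t^2=e^2\tau^2$. The families $\cO_C$, $\cO_D(-P)$ and $\cO_P(-D)$ are resolved by exterior products of line bundles on $|L-P|\times X_t$, so they do not contribute to $\ch(\cG)/\tau$. Hence $\mu=\sum_j\sigma_j^*\tau_t$, and $\nu$ lies in the ideal generated by the $\sigma_j^*\tau_t$. Since $\tau_t^3=0$, the class $\gamma_0$ is a multiple of $\prod_j\sigma_j^*\tau_t^2$. So $(\sigma_1,\ldots,\sigma_n)$ dominates $X_t^n$, which forces $Z'=\emptyset$ and $\Phi=\Phi_P$.

On $\Phi_P$ the coefficient of $w$ in $\ch_3(\cG)/\tau$ is $\mu$, and in $\ch_2(\cG)/f$ it is $-(d-2)$. Thus $\nu-2w\mu/d$ lies in $\rH^4(\Phi_P)$, and since $\dim\Phi_P=2n$ we find
\[
	\int_{\Phi_P}\gamma_0=\Big(\frac{2w}{d}\Big)^b\int_{\Phi_P}\mu^{2n}
	=\Big(\frac{2w}{d}\Big)^b\,\frac{(2n)!}{2^n\,n!}\,(e^2\tau^2)^n\neq0.
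\]
By Lemma \ref{lemma:local} and the self-intersection formula, the coefficient of $[\Phi_P]$ in $\zeta$ is
\[
	\frac{m_P}{(-2w)^{r_1}(2w)^{r_2}},
\]
where $m_P>0$ is the multiplicity of $Q^T$ along $\Phi_P$. So $S_1(0)$ is a non-zero multiple of $\sum_Pm_P$.
\end{proof}

\subsection{The extreme fixed loci}

Consider a geometric point of $\bar Q_0$. Write $\cO_W=\cO_C/I_1$. Then $\cO_W$ and $I_2$ are supported over finitely many points of $B^\circ$. We call $x\in B^\circ$ \emph{special} if $W$ contains a curve over $x$, or if $I_2$ is non-zero over $x$. Let $s$ be the number of special points. The part $Z$ of $W$ over the other points is finite, and we denote its length by $r$.

\begin{lemma}\label{lemma:count}
We have $r+5s\leq n+\delta+O(1)$.
\end{lemma}

\begin{proof}
More generally, take a geometric point of $\bar Q$ at which the first projection $\cK\to\cO_C$ is an isomorphism over the generic point of $B$. Denote its kernel by $I_2$ and its cokernel by $\cO_W$. For $x\in B^\circ$, and at points of $Q'$ for all $x\in B$, put
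\[
	e_x:=\chi(\cO_{W,x}\otimes A^5)-\chi(I_{2,x}\otimes A^5),
\]
where the subscript denotes the part supported over $x$.

By (\ref{eq:vanishing}) the first term equals $h^0(\cO_{W,x}\otimes A^5)$. This is the length of $W_x$ if $W_x$ is finite. It is at least $5$ otherwise, since $A$ is very ample.

For the second term, assume that the fiber $F$ over $x$ satisfies
\begin{equation}\label{eq:good}
	\rH^0(F,A^{10-N})=0.
\end{equation}
By the snake lemma, the subsheaf of $\cO_C\otimes A^{10}$ killed by a uniformizer at $x$ embeds in $A^{10-N}|_F$. It has no sections, so neither does $I_{2,x}\otimes A^{10}$. Hence either $I_{2,x}=0$, or $I_{2,x}$ is one-dimensional and $\chi(I_{2,x}\otimes A^5)\leq-5$. So (\ref{eq:good}) implies $e_x\geq0$, and $e_x\geq5$ if $x$ is special.

Condition (\ref{eq:good}) holds for all fibers of $\cX$, by (\ref{eq:vanishing}) and duality. For $\cY$ it fails on a closed subset of $V\times B$ which is finite over $V$, since the generic fiber of each $Y_t\to B$ is integral. So on each geometric fiber of $\cY\to V$ it fails for $O(1)$ points $x$.

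It remains to show that all $e_x$ are non-negative, and that $\sum_{x\in B^\circ}e_x\leq n+\delta$. At a point of $Q'$ this follows from the above and (\ref{eq:hilbert}). Any other point is the specialization of a point of $Q'$ along a discrete valuation ring $R$. The derived direct image of the cone of $\cK\otimes A^5\to\cO_C\otimes A^5$ is a perfect complex on $B^\circ_R$. It is acyclic at the generic point of the special fiber. So its determinant defines a horizontal divisor on $B^\circ_R$, which restricts to $\sum e_x\,x$ on both geometric fibers. This divisor is effective of degree at most $n+\delta$ on the generic fiber, and hence also on the special fiber.
\end{proof}

\begin{proposition}\label{prop:extreme}
With $c(i)$ as in (\ref{eq:c}), the function $i\mapsto c(i)S_0(i)$ is a polynomial of degree $O(1)$.
\end{proposition}

\begin{proof}
Let $\Phi\subset\bar Q_0$ be a subvariety, and apply Lemma \ref{lemma:count} to its geometric generic point. After replacing $\Phi$ by a smooth alteration, the special points define a morphism $\Phi\to\Theta:=V\times B^s$, and $Z$ extends to a finite flat subscheme of $\cY\times_V\Phi$. Over $B^\circ$ it is contained in $W$. The kernel $\cV$ of $\cO_W\to\cO_Z$ and the sheaf $I_2$ are flat over $\Phi$, so they are everywhere supported over the $s$ special points. We have
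\[
	\ch\cG=(1-e^w)\ch\varphi_*\cO_C+e^w\ch\varphi_*\cO_Z
	+e^w\ch\varphi_*\cV-e^{-w}\ch\varphi_*I_2,
\]
where $e^{\pm w}$ denotes the exponential series.

By Lemma \ref{lemma:small} the last two terms contribute small classes to $\ch(\cG)/\tau$ and $\ch(\cG)/f$. The class $\ch(\varphi_*\cO_C)/\tau$ is small as well, because over a point of $V$ the family $\cO_C$ is resolved by exterior products of line bundles. Modulo small classes we therefore have $\mu\equiv\mu(\varphi_*\cO_Z)$ and
\[
	\ch_3(\cG)/\tau\equiv\ch_3(\varphi_*\cO_Z)/\tau+w\mu,\qquad
	\ch_2(\cG)/f\equiv\ch_2(\varphi_*\cO_Z)/f-dw.
\]
The terms in $w$ cancel in $\nu$, so that $\nu\equiv\nu(\varphi_*\cO_Z)$. By Proposition \ref{prop:polynomial}, the function $c(i)\int_\Phi\gamma_i$ is a polynomial of degree at most
\[
	2r-(v-2)+10(u+s)\,\leq\,2(n+\delta)-v+O(1).
\]
The right-hand side is $O(1)$, since $v=2n+2\delta+O(1)$.
\end{proof}

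\subsection{Proofs of the theorems}\label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X\to B$ be an elliptic fibration, $E$ the Jacobian of its generic fiber, and $J\to B$ the minimal model of $E$. There is a dominant rational map from $X$ to $J$, so $J$ is supersingular. By the Leray spectral sequence and the Shioda--Tate formula, $b_2-\rho$ depends only on $E$. So it suffices to treat $J$.

Suppose that $E$ is constant, say $J=B\times E_0$. If $g=0$ there is nothing to prove. Otherwise $\rH^1_\crys(B)\otimes\rH^1_\crys(E_0)$ has slope $1$, so $E_0$ and the Jacobian of $B$ are supersingular. The latter is then isogenous to $E_0^g$ by \cite{Oort74}, and $\rho(J)=2+4g=b_2(J)$.

Suppose that $E$ is not constant and that $\rho(J)<b_2(J)$. By (\ref{eq:relation}) and Proposition~\ref{prop:middle} we have $S_0(i)=-S_1(i)$. By Proposition \ref{prop:sections} the function $c(i)S_0(i)$ vanishes for $1\leq i\leq b/2$, but not for $i=0$. Since $b/2=l+O(1)$, this contradicts Proposition~\ref{prop:extreme} when $l$ is large.
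\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bsd}]
Let $J/\bF_q$ be the minimal elliptic surface of $E$. The eigenvalues of Frobenius on $\rH^2(J_{\bar\bF_q})$ are the reciprocal roots of $L(E,T)$, together with those on the span of the zero section and the fiber components. So $J$ is supersingular, and it satisfies the Tate conjecture by Theorem~\ref{thm:main}. This implies the three assertions by the results of Tate, Milne and Kato--Trihan \cite{Tate66b,Milne75,KatoTrihan03}, see also \cite{Ulmer11}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tate}]
Over $\bar\bF_p$, a surface that is not of general type is elliptic, or uniruled, or birational to an abelian or K3 surface. The first case is Theorem \ref{thm:main}. In the second case $\rho=b_2$, since this property passes from a ruled surface to any surface it dominates. For abelian surfaces the conjecture is due to Tate \cite{Tate66a}, and for supersingular K3 surfaces it is proved in \cite{Maulik14,Charles13,MadapusiPera15,KimMadapusiPera16,IIK21}.
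\end{proof}

\end{document}
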